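\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Hc{{\mathcal H}}
\def\Dc{{\mathcal D}}
\def\Gc{{\mathcal G}}
\def\Sc{{\mathcal S}}
\def\Zc{{\mathcal Z}}
\def\Cc{{\mathcal C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Minkowski inequality without convexity]{The Minkowski inequality without convexity in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every sufficiently high dimension, round spheres are the unique minimizers of total absolute mean curvature among closed embedded Euclidean hypersurfaces of given area. In particular, in these dimensions the Minkowski inequality holds for all mean convex domains. As an application, the convexity of the horizon can be replaced by mean convexity in the Penrose inequalities of Lam and of de Lima and Gir\~ao. The proof combines hulls of constant mean curvature with a convex potential of bounded Hessian and a flux formula for its Newton tensor.
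\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega\subset\R^{n+1}$ be a bounded open set with smooth boundary $\Sigma$, outward unit normal $\nu$ and mean curvature $H$, so that $H=n$ on the unit sphere. The {\em Minkowski inequality} asserts that
\begin{equation}\label{mink}
\int_\Sigma H\geq n\,\omega_n^{1/n}A^{(n-1)/n}
\end{equation}
if $\Omega$ is convex, where $A$ and $\omega_n$ are the areas of $\Sigma$ and $\mathbb S^n$.

This inequality is what turns integral formulae for the ADM mass into Penrose inequalities. Let $(Z,h)$ be an asymptotically flat manifold of dimension $n+1$. Let $(M,g)$ be an asymptotically flat hypersurface of $Z\times\R$ with unit normal $\mathbf n$, which meets a horizontal slice orthogonally along its boundary $\Sigma$. Extending work of Lam \cite{L}, de Lima and Gir\~ao \cite{dLG} showed that
\begin{equation}\label{mass}
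m_g=m_h+\frac1{2n\omega_n}\int_\Sigma H+\frac1{2n\omega_n}\int_M\Theta\left(R_g-R_h+{\rm Ric}_h(\mathbf n^t,\mathbf n^t)\right).
\end{equation}
Here $H$ is computed in the slice, and $\Theta$ and $\mathbf n^t$ are the vertical and horizontal components of $\mathbf n$. Both papers assume that $\Sigma$ is convex in order to use (\ref{mink}).

Whether (\ref{mink}) holds under the natural condition $H\geq0$ is a long-standing question. Guan and Li \cite{GL} proved it for star-shaped domains. Huisken proved it for outward minimizing domains by means of the flow in \cite{HI}; see \cite{FS}. For arbitrary $\Omega$, Agostiniani, Fogagnolo and Mazzieri \cite{AFM} obtained
\begin{equation}\label{afm}
\int_\Sigma|H|\geq n\,\omega_n^{1/n}(A^*)^{(n-1)/n},
\end{equation}
where $A^*$ is the least perimeter of a set containing $\Omega$. This does not see the area hidden inside the least area enclosure. Brendle's Sobolev inequality \cite{B} sees all of $A$, but its constant is that of the flat disc. If $H$ changes sign, (\ref{mink}) fails even near the sphere \cite{CEK}.

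The case $n=2$ was recently settled by Li and Li \cite{LL}, Fogagnolo and Mazzieri \cite{FM}, and Luo and Wei \cite{LW}. These proofs depend on the dimension, and the problem is recorded in \cite{FM} as open for every $n\geq3$. We solve it in all but finitely many dimensions.

\begin{theorem}\label{main}
There exists $n_0$ such that, for $n\geq n_0$, every nonempty bounded open set $\Omega\subset\R^{n+1}$ with smooth boundary satisfies
\[
\int_\Sigma|H|\geq n\,\omega_n^{1/n}A^{(n-1)/n},
\]
with equality only for balls. In particular, (\ref{mink}) holds whenever $H\geq0$.
\end{theorem}

Together with (\ref{mass}), this gives the following relative Penrose inequality.

\begin{corollary}
Let $n\geq n_0$. In the setting of (\ref{mass}), assume that the integrand over $M$ is nonnegative and that $\Sigma$ bounds a region of the slice isometric to a mean convex Euclidean domain. Then
\[
m_g\geq m_h+\frac12\left(\frac A{\omega_n}\right)^{\frac{n-1}n},
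\]
and equality forces $\Sigma$ to be a round sphere.
\end{corollary}

\begin{remark}
The horizon is not assumed to be outer minimizing in $M$, and $R_g$ may be negative. So the corollary is not contained in the Riemannian Penrose inequality, which Bi and Zhu \cite{BZ} have obtained in all dimensions.
\end{remark}

\begin{remark}
The number $n_0$ given by the proof is very large and we do not compute it. The dimensions $3\leq n<n_0$ remain open.
\end{remark}

Let us describe the argument. If a vector field of length at most $1$ has divergence at least $\lambda$ on every hyperplane, then $\int|H|\geq\lambda A$. We apply this principle to the {\em difference} between $\Sigma$ and its least area enclosure, as was done with the position vector in \cite{FM} and \cite{LW}. In higher dimensions the position vector must be replaced by the gradient of a convex potential, and the difference cannot be treated as a positive measure. We therefore show that, up to a small error, $\Sigma$ contains a closed sheet which carries the same flux as the enclosure. The error is affordable because the potential has Hessian bounded by a power of $\log n$. A first application of this scheme shows that a counterexample would have a nearly round hull. A second one, with all errors proportional to the deviation from the ball, finishes the proof.

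This paper is organized as follows. Sections \ref{hulls}--\ref{iso} contain four tools: a monotonicity formula for hulls, an estimate for thin parts of a hypersurface, the potential, and a dimension-free stability estimate for the isoperimetric inequality. In Section \ref{flux} we prove the flux inequality and construct the outer sheet. Theorem \ref{main} is proved in Section \ref{proof}.

\section{The geometry of hulls}\label{hulls}

From now on $n$ is large and
\[
N=n+1,\qquad \ell=\log n,\qquad K=\ell^5,\qquad k=nK^{20}.
\]
The letters $C,c$ denote positive absolute constants, and $a\lesssim b$ means $a\leq Cb$. The symbol $o(1)$ refers to $n\to\infty$ and is uniform in $\Omega$.

{\em All areas, volumes and integrals are divided by $\omega_n$.} We write $\Hc$, $P$ and $|\cdot|$ for area, perimeter and volume, so that $P(B_1)=1$ and $|B_1|=1/N$. The isoperimetric inequality reads
\begin{equation}\label{isop}
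P(F)\geq f^{n/N}\geq f-N^{-1}f\log f,\qquad f=N|F|.
\end{equation}
We put $M(F)=\int_{\partial F}|H|$ and denote the tangential divergence by $\dv^T$. We scale $\Omega$ so that $A=1$.

We use the standard regularity theory for the obstacle problem; see \cite[Theorem 1.3]{HI}, \cite{SWZ} and \cite{M}. Suppose that $p$ is smooth and bounded, and that a bounded set $F$ locally minimizes $P(F)-\int_Fp$ among sets containing $\Omega$. Then $F$ may be taken open and satisfies density estimates. Its boundary is $C^{1,1}$ outside a closed set of dimension at most $N-8$ which misses $\Sigma$. The mean curvature equals $p$ off $\Sigma$. Almost everywhere on $\Sigma\cap\partial F$ it equals that of $\Sigma$ and is at least $p$. Moreover $\int_{\partial F}\dv^TX=\int_{\partial F}HX\cdot\nu$, and the outer Minkowski content of $\overline F$ is $P(F)$.

Let $\Omega^s$ be the $s$-neighborhood of $\Omega$, with $s\geq0$ small. For $0\leq h\leq n-K$ put
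\[
\mathcal E(h,s)=\min\{P(F)-h|F|:\ F\supset\Omega^s,\ |F|\leq1\}.
\]
By (\ref{isop}) the energy is at least $K|F|/2$. Hence minimizers exist, since parts escaping to infinity have positive energy. They are bounded and have volume at most $4/K$, so the volume constraint is inactive. By submodularity of the perimeter they increase with $h$. For almost every $h$ their volume is $-\partial_h\mathcal E$.

Let $E_h$ be a minimizer for $s=0$, and set
\[
h_0=0,\quad h_1=n/2,\quad h_2=n-K,\qquad F_i=E_{h_i},
\]
\[
\gamma=\int_0^{h_2}\big(P(E_h)-P(F_0)\big)\,dh+(n-1-h_2)\big(P(F_2)-P(F_0)\big)\geq0.
\]

\begin{proposition}\label{mono}
The minimizer $F_2$ can be chosen so that
\[
M(F_0)-(n-1)P(F_0)\geq M(F_2)-(n-1)P(F_2)+\gamma.
\]
\end{proposition}

\begin{proof}
If $|z|<s$, then $E_h+z$ is a minimizer for the obstacle $\Omega+z\subset\Omega^s$. By submodularity it lies in the largest minimizer for $\Omega^s$. The latter thus contains $E_h+B_s$, whose volume is at least $|E_h|+sP(E_h)-o(s)$. Integrating in $h$ and using Fatou's lemma,
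\begin{equation}\label{mixed}
[\mathcal E(0,s)-\mathcal E(0,0)]-[\mathcal E(h_2,s)-\mathcal E(h_2,0)]\geq s\int_0^{h_2}P(E_h)\,dh-o(s).
\end{equation}
Take a compactly supported vector field which near $\Sigma$ is the gradient of the signed distance. Its flow maps $\Omega$ to $\Omega^s$. Flowing $F_0$ forward, we see that the first bracket is at most $sM(F_0)+o(s)$.

Along a sequence $s\to0$, minimizers for $\mathcal E(h_2,s)$ converge, together with their perimeters, to a minimizer $F_2$. Their first variations then converge as well. Flowing them backward, we see that the second bracket is at least $s\int_{\partial F_2}(H-h_2)-o(s)$. So (\ref{mixed}) gives $M(F_0)\geq M(F_2)-h_2P(F_2)+\int_0^{h_2}P(E_h)\,dh$, which is the assertion.
\end{proof}

For $h>h_1$, minimality of $F_1$ gives $h_1|E_h\setminus F_1|\leq P(E_h)-P(F_0)$. Hence
\begin{equation}\label{gam}
\begin{gathered}
P(F_2)-P(F_0)+n|F_2\setminus F_1|\lesssim\gamma/K,\\
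P(F_1)-P(F_2)+h_2|F_2\setminus F_1|=\int_{h_1}^{h_2}|E_h\setminus F_1|\,dh\lesssim\gamma/n.
\end{gathered}
\end{equation}

By a {\em hull} we mean a set $F\subset F_2$ which minimizes $P(F)-\int_Fp$ among sets of volume at most $1$ containing $\Omega$, for some smooth $p$ with $|p|\leq k$. Let $\varphi\geq0$ be Lipschitz. Comparing $F$ with $F\cup(F_2\cap\{\varphi>s\})$ and integrating in $s$, we get
\begin{equation}\label{local}
\int_{\partial F}\varphi\leq\int_{\partial F_2}\varphi+\int_{F_2}\big(\|p\|_\infty\varphi+|\nabla\varphi|\big).
\end{equation}

\section{Thin parts of a hypersurface}

Let $z$ be a standard Gaussian vector in $\R^N$ and put $Q_\sigma g(x)=\mathbb E\,g(x+\sigma z)$. For a measure $\mu$, we write $Q_\sigma\mu$ for the density of its convolution with the law of $\sigma z$. The next lemma is an averaged relative of Huisken's monotonicity formula \cite{H}. It requires only an $L^1$ bound on the mean curvature, and its constants do not depend on $n$.

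\begin{lemma}\label{gauss}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $V$ be a compactly supported integral $n$-varifold of mass $m$, whose first variation is a measure $\mathbf F$. Put $\theta=\sqrt{2\pi}\,\sigma Q_\sigma\|V\|$. Then
\[
\int\mathbb P\big(\theta(y+\sigma z)\leq\epsilon_0\big)\,d\|V\|(y)\leq\frac m{100}+2\sigma|\mathbf F|(\R^N).
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be smooth, concave and nondecreasing, with $\Psi(s)=s$ for $s\leq\epsilon_0$ and $\Psi\leq2\epsilon_0$. The left-hand side is at most
\[
I(\sigma)=\frac1{\sqrt{2\pi}\,\sigma}\int\Psi(\theta)\,dx=\int\mathbb E\,\frac{\Psi(\theta)}\theta(y+\sigma z)\,d\|V\|(y).
\]
At points with a tangent plane, $\liminf_{\sigma\to0}\theta(y+\sigma z)\geq e^{-|z^\perp|^2/2}$. So $\limsup_{\sigma\to0}I\leq m/100$ if $\epsilon_0$ is small.

Put $u=\Psi/\theta-\Psi'\geq0$, as a function of $\theta$. It vanishes for $\theta\leq\epsilon_0$, and $-\Psi''=u/\theta+u'$. Since $\sigma\partial_\sigma\theta=\theta+\sigma^2\Delta\theta$,
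\[
\sqrt{2\pi}\,\sigma^2I'=\int\big((u/\theta+u')\sigma^2|\nabla\theta|^2-u\theta\big).
\]
Write $\langle\cdot\rangle$ for the conditional expectation given $y+\sigma z=x$. Let $b=\theta\langle z^\perp\rangle$ and $f=\sqrt{2\pi}\,\sigma Q_\sigma\mathbf F=\theta\langle z^T\rangle/\sigma$. Differentiating the kernel gives $b=-\sigma(\nabla\theta+f)$ and
\[
\theta-\sigma\dv b=\theta\langle|z^\perp|^2\rangle\geq|b|^2/\theta\geq\sigma^2(|\nabla\theta|^2+2\nabla\theta\cdot f)/\theta.
\]
Multiply by $u$ and integrate by parts. The result is
\[
\sqrt{2\pi}\,I'\leq-\int(2u/\theta+u')\nabla\theta\cdot f=\int\nabla(\Psi/\theta+\Psi')\cdot f.
\]
Thus $I'\leq\sigma\int\nabla Q_\sigma(\Psi/\theta+\Psi')\cdot d\mathbf F\leq2|\mathbf F|(\R^N)$.
\end{proof}

Let $\mathcal N$ be the standard normal distribution function. For a nonconstant function $0\leq g\leq1$ put
\[
D=-\mathcal N^{-1}(Q_\sigma g).
\]
This function is $\sigma^{-1}$-Lipschitz; see \cite{BGL}.

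\begin{lemma}\label{cheeger}
There is an absolute constant $r_0\geq3$ with the following property. Let $V$ be a finite sum of hypersurfaces, each equal to $\Sigma$ or to the boundary of a hull. Let $\mu\leq2\|V\|$ be a measure with $g\geq\min(1,\sigma Q_\sigma\mu)$. Let $\varphi\geq0$ be Lipschitz and supported in $\{D\geq r_0\}$, and let $F$ be a hull with $g=1$ on $F\cap\{\varphi>0\}$. Then
\begin{gather}
\int\varphi\,d\mu\leq\frac18\int_V\varphi+C\sigma\int_V(\varphi|H|+|\nabla\varphi|),\label{ch1}\\
\int_F\varphi\leq2\sigma\Big(\int_{\partial F}\varphi+\int_F|\nabla\varphi|\Big).\label{ch2}
\end{gather}
\end{lemma}

\begin{proof}
Apply Lemma \ref{gauss} to $V_s=V\cap\{\varphi>s\}$, of mass $m_s$. Distribute $y$ according to $\mu$ restricted to $V_s$, and put $x=y+\sigma z$. We consider three events.

By Markov's inequality, the event $\sigma Q_\sigma\mu(x)\geq\epsilon_0/100$ has measure at most $\mu(V_s)/2$, if $r_0$ is large. The event $\theta(x)\leq\epsilon_0$ has measure at most $m_s/50+4\sigma\|\delta V_s\|$. On the remaining event $Q_\sigma\mu\leq\frac{\sqrt{2\pi}}{100}Q_\sigma\|V_s\|$, so it has measure at most $m_s/30$. Adding, and integrating in $s$ by the coarea formula, we get (\ref{ch1}).

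For (\ref{ch2}), put $f=\varphi\chi_F$. Then
\[
\int f=\int fg\leq\int|f-Q_\sigma f|+\int fQ_\sigma g\leq\sigma\int|Df|+\frac12\int f.\qedhere
\]
\end{proof}

We use these inequalities with exponential weights, in the manner of Agmon. Fix a small absolute constant $c_0$. For $r\geq2r_0$ let $\psi_r$ vanish on $(-\infty,r_0]$, equal $1$ on $[r,\infty)$, and be an affine function of $e^{c_0s}$ in between. Then
\begin{equation}\label{weight}
0\leq\psi_r'\leq c_0\psi_r+Ce^{-c_0r}\chi_{[r_0,\infty)}.
\end{equation}

\begin{proposition}\label{thick}
Let $R_1\in\R$. Suppose that, within $\{|x|>R_1\}$, the volume of $F_2$ and the areas and total absolute mean curvatures of $\Sigma$ and $\partial F_2$ are at most $a$. Then there is a compact set $X$ with $|X+B_{n^{-10}}|\leq e^{C\ell^2}a$ such that $O=\overline{F_2}\cap(X\cup\{|x|\leq R_1+n^{-9}\})$ satisfies
\[
\Hc(\Sigma\setminus O)+\Hc(\partial F\setminus O)+|F_2\setminus O|\lesssim n^{-10}a\quad\text{for every hull }F.
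\]
\end{proposition}

\begin{proof}
Take $\sigma=n^{-10}$ and $V=\Sigma+\partial F_2$. Let $\mu$ be the restriction of $\|V\|$ to $\{|x|>R_1\}$, which we may assume is nonzero. Put
\[
g=\max\big(\chi_{F_2\cap\{|x|>R_1\}},\min(1,\sigma Q_\sigma\mu)\big),\qquad r=30\ell/c_0,\qquad X=\{D\leq r\}.
\]
Since $\int g\lesssim a$, Markov's inequality gives $|\{D\leq r+1\}|\leq e^{C\ell^2}a$.

Let $\varphi=\psi_r(\min(D,(|x|-R_1)/\sigma))$. Insert (\ref{weight}) in (\ref{ch1}) and (\ref{ch2}), and absorb the terms containing $c_0\psi_r$. This gives $\int_V\varphi\lesssim\sigma a$, then $\int_{F_2}\varphi\lesssim\sigma^2a$, and hence $\int_{F_2}|\nabla\varphi|\lesssim\sigma a$. Now use (\ref{local}).
\end{proof}

\section{A convex potential with bounded Hessian}\label{potential}

For a symmetric matrix $B$ with eigenvalues $b_1\leq\dots\leq b_N$, let $\Sc(B)=b_1+\dots+b_n$. This is the least trace of $B$ on a hyperplane. For $0\leq B\leq K$ put
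\[
\Gc(B)=\sum_{i\leq n}\Big(b_i-\frac{K^3}n(b_i-1)^2\Big),\qquad\Gamma(B)=\sum_{i\leq n}(b_i-1-\log b_i).
\]
The summand of $\Gc$ is concave and increasing on $[0,K]$. So $\Gc$ is a minimum over hyperplanes of concave nondecreasing functions of $B$, and has the same two properties. Also $\Gc\geq-n$. Since $\sum_{i\leq n}(b_i-1)^2\leq2K\Gamma$,
\begin{equation}\label{det}
0\leq\Sc-\Gc\leq\Gamma/10,\qquad\det B=b_Ne^{\Sc-n-\Gamma}\leq b_Ne^{\Gc-n-9\Gamma/10}.
\end{equation}

We estimate the image of a gradient map as in the Alexandrov-Bakelman-Pucci method \cite{B}. The upper bound on the Hessian is suggested by the potentials of weak optimal transport \cite{GJ}.

Let $v$ be convex with $D^2v\leq K$, and put $\pi(x)=x-\nabla v(x)/K$. The preimages of points under $\pi$ are convex, and we call them {\em fibres}. Let $q(x)=|x|^2/2$.

\begin{proposition}\label{exist}
Let $O\neq\emptyset$ be compact, $1\leq R\leq1+1/n$, $|\lambda-n|\leq1$, and let $\eta>0$ be small. There are a convex $R$-Lipschitz function $v$ with $B=D^2v\leq K$, a number $\lambda'\leq\lambda$ and a set $\Cc$ such that either
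\[
{\rm(i)}\ \ \lambda'=\lambda,\ v\leq q,\ \Cc=\{v=q\},\qquad\text{or}\qquad{\rm(ii)}\ \ \Cc=\emptyset,
\]
and the following hold with $L(x)=\lambda'-\dist(x,O)/\eta$.
\begin{enumerate}
\item[(a)] $\Gc(B)\geq L$ and $\tr B\leq n+CK^4$ almost everywhere.
\item[(b)] Call $x$ {\em regular} if $|\nabla v(x)|<R$ and $\nabla v$ is differentiable at $x$ with $B(x)>0$. Almost every $\xi\in B_R$ equals $\nabla v(x)$ for a unique $x$, and this $x$ is regular.
\item[(c)] If $x\notin\Cc$ is regular, then $\Gc(B(x))\leq L(\bar x)$, where $\bar x$ maximizes $L$ on the fibre through $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau=1/K$. The Moreau envelope of a convex function $u$ is
\[
v(x)=\min_y\big(u(y)+K|x-y|^2/2\big).
\]
The minimum is attained at $\pi(x)$, and the fibre over $y$ is $y+\tau\partial u(y)$. If $u$ is smooth and $S=D^2u(\pi(x))$, then $D^2v(x)=S(I+\tau S)^{-1}$. The operator $\Gc_\tau(S)=\Gc(S(I+\tau S)^{-1})$ is concave and nondecreasing on $S\geq0$. So, for convex $u$, an almost everywhere inequality $\Gc_\tau(D^2u)\geq f$ with $f$ continuous passes to mollifications, to locally uniform limits and to maxima. The envelope of $q/(1-\tau)$ is $q$.

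For large $j$, let $\mathcal U_j$ be the set of convex $R$-Lipschitz functions with $-3nj\leq u\leq q/(1-\tau)$. It is convex and compact for local uniform convergence. For $u\in\mathcal U_j$ put
\[
f_u(y)=\max_x\big(\lambda-\dist(x,O)/\eta-j|\pi(x)-y|\big).
\]
Let $\mathcal T(u)$ be the largest $w\in\mathcal U_j$ with $\Gc_\tau(D^2w)\geq f_u+w/j$. The constant $-3nj$ is such a function. The inequality is vacuous outside a ball $B_\rho$, $\rho\geq1$, independent of $u$ and $j$. Subtracting a constant from a competitor shows that $|\mathcal T(u)-\mathcal T(u')|\leq j\sup_{B_\rho}|f_u-f_{u'}|$. So $\mathcal T$ is continuous and has a fixed point $u_j$ by Schauder's theorem. By maximality,
\begin{equation}\label{growth}
u_j(y)\geq u_j(0)+R(|y|-2\rho).
\end{equation}

Pass to a subsequence. If $u_j(0)$ is bounded, let $u=\lim u_j$; this is case (i). Otherwise let $u=\lim(u_j-u_j(0))$ and $\lambda'=\lambda+\lim u_j(0)/j$; this is case (ii). Let $v$ be the envelope of $u$. Mollifying $u_j$, taking envelopes and passing to the limit gives $\Gc(B)\geq L$. Assertion (b) follows from (\ref{growth}) and the area formula.

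For (c), let $0<B'<B(x)$ and $y=\pi(x)$. The quadratic with gradient $\nabla v(x)$ at $y$ and Hessian $B'(I-\tau B')^{-1}$ touches $u$ strictly from below at $y$, locally. Up to a constant, it therefore touches $u_j$ from below at points $y_j\to y$. There $u_j<q/(1-\tau)$; in case (i) this holds because $u(y)=q(y)/(1-\tau)$ would give $x\in\Cc$. If $\Gc(B')>f_{u_j}(y_j)+u_j(y_j)/j$, we could slightly flatten and raise the quadratic and take its maximum with $u_j$ near $y_j$, against maximality. So the opposite inequality holds. Let $j\to\infty$ and then $B'\to B(x)$.

Finally, by (c), $\tr B\leq n+CK^4$ at regular points outside $\Cc$, while $B\leq I$ on $\Cc$. Thus the Legendre transform satisfies $\tr(D^2v^*)^{-1}\leq n+CK^4$ almost everywhere in $B_R$. This convex condition persists if we mollify $v^*$ and add a small convex barrier on a slightly smaller ball. Transforming back and passing to the limit gives the trace bound in (a).
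\end{proof}

Let $\Zc$ be the set of regular points outside $\Cc$. We choose $\bar x$ as a Borel function of $\pi(x)$. By (c), $\dist(\bar x,O)\leq3n\eta$.

\begin{lemma}\label{conc}
Let $x_0,x_1$ lie in one fibre, and suppose that $B$ exists at $x_s=(1-s)x_0+sx_1$, where $0\leq s\leq1$. Then $\Sc(B(x_s))\geq(1-s)L(x_0)$. If $B(x_1)$ exists, the term $s\,\Gc(B(x_1))$ can be added on the right.
\end{lemma}

\begin{proof}
Use $\pi(x_s+h)$ as a competitor in the definitions of $v(x_0+h)$ and $v(x_1+h)$. This shows that $v(x+h)-v(x)$ is concave in $x$ along the fibre. Average over $h$ in a small sphere contained in a hyperplane. At $x_0$ use that the trace of $B$ on this hyperplane is at least $L$ almost everywhere, and that $L$ is continuous.
\end{proof}

\begin{lemma}\label{crude}
Let $s=n^{-11}$. Let $\Zc_s$ be the set of points $(1-s)\bar x+sx'$, where $x\in\Zc$ and $x'$ lies in the fibre through $x$. Then $\int_\Zc e^{-\Gamma/2}\leq n^C|\Zc_s|$. Consequently, by (\ref{det}),
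\begin{equation}\label{crude2}
|\nabla v(\Zc)|\leq n^Ce^{\lambda'-n}|\Zc_s|,\qquad|\nabla v(\Zc\cap\{\Gamma\geq K/8\})|\leq e^{\lambda'-n-K/21}|\Zc_s|.
\end{equation}
\end{lemma}

\begin{proof}
By Lusin's theorem, and at the cost of a factor $3n$, it suffices to treat the fibres over a compact set $\mathcal Y$ on which $\bar x$ is continuous and $L_0\leq L(\bar x)\leq L_0+1$. Let $\phi=q+\tau u$, whose subdifferentials are the fibres, and let
\[
\phi_-(y)=\max_{y'\in\mathcal Y}\big(\phi(y')+\bar x(y')\cdot(y-y')\big).
\]
As fibres are disjoint, $\partial\phi_-(y)=\{\bar x(y)\}$ on $\mathcal Y$. The Monge-Amp\`ere measure of $(1-s)\phi_-+s\phi+Nq$ dominates that of $s\phi+Nq$. Evaluate both on $\mathcal Y$, using the injective maps $x+N\pi(x)$ and $sx+N\pi(x)$. This gives
\[
\int_{\Zc_s\cap\pi^{-1}\mathcal Y}\det\big(I+N(I-\tau B)\big)\geq\int_{\pi^{-1}\mathcal Y}\det\big(sI+N(I-\tau B)\big).
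\]

The function $a(b)=\log(1+N(1-\tau b))$ is concave, with $-2\tau\leq a'(1)<0$. Put $a_0=Na(1)+a'(1)(L_0-N)$. On the left, $\tr B\geq L_0-1$ by Lemma \ref{conc}, so the logarithm of the integrand is at most $a_0+1$.

On the right, at a point of $\Zc$, we have $\tr B\leq L_0+1+\Gamma/10+K$. For $b_i\leq K/2$ we expand $a$ at $1$, using $|a''|\lesssim\tau^2$; replacing $1$ by $s$ in the logarithm costs at most $2/N$. There are at most $1+C\Gamma/K$ other eigenvalues, and each costs at most $C\ell$. So the logarithm of the integrand is at least $a_0-C\ell-C\ell\Gamma/K$.
\end{proof}

Let $\Zc'=\Zc\cap\{\Gamma<K/8\}$. On this set $b_n<K/2$, so each fibre meeting it is a point or a segment.

\begin{lemma}\label{chord}
Let $0\leq g\leq1$ be Lipschitz with compact support, and let $S\subset\overline B_R$ be a Borel set. Let $\Zc''$ be the set of $x\in\Zc'$ with $g(\bar x)=1$ and $\nabla v(x)\in S$. Then
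\[
|\nabla v(\Zc'')|\leq e^{\lambda'-n}\Big(\int_{\Zc''}g\,b_N+\int I_S\Big),\qquad I_S=\sup_{|e|=1}\,(-\partial_eg)_+\int_0^\infty\chi_S(\nabla v+se)\,ds.
\]
The last integral in the inequality may be restricted to the fibres meeting $\Zc''$. Moreover $I_S\leq R|\nabla g|+\nabla v\cdot\nabla g$, and the integral of this function over $\R^N$ is $R\int|\nabla g|-\int g\tr B$.
\end{lemma}

\begin{proof}
By (\ref{det}) we must show that $K\int_{\Zc''}(1-g)e^{-\Gamma/2}\leq\int I_S$. Only segments contribute. They lie over the set where $u$ is not differentiable, which is countably $n$-rectifiable. The coarea formula \cite[3.2.22]{F} therefore applies to $\pi$, with Jacobian $J=\prod_{i\leq n}(1-\tau b_i)$.

Let $x\in\Zc''$, and let $x'$ be a point of $[\bar x,x]$ at which $B$ exists. By Lemma \ref{conc} and (c), $\Sc(B(x'))\geq\Gc(B(x))$. Expand the concave function $\log(1-\tau b)$ at $b=1$ and use (\ref{det}). This gives $J(x')\leq J(x)e^{\Gamma(x)/2}$.

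If $e$ is the direction from $\bar x$ to $x$, then $1-g(x)\leq\int_{[\bar x,x]}(-\partial_eg)_+$, and $\nabla v$ moves with velocity $Ke$ along the fibre. By Fubini's theorem, on almost every fibre the integral of $K(1-g)e^{-\Gamma/2}/J$ over $\Zc''$ is at most that of $I_S/J$. The last assertions follow from $S\subset\overline B_R$ and an integration by parts.
\end{proof}

We apply this lemma with a {\em collar function} of a compact set $X$. This is a function of $\dist(\cdot,X)$ which equals $1$ up to distance $3n\eta$ and then falls linearly to $0$ over a length $\eta'$. We choose $\eta\ll\eta'$ so small that the resulting errors are negligible. This choice does not depend on $v$.

\begin{corollary}\label{ergodic}
Suppose that $|O+B_{n^{-10}}|\leq e^{C\ell^2}$ and that $O$ lies in a compact set $X$ with outer Minkowski content $P(X)$. In case {\rm(ii)}, the number $\Lambda=n-\lambda'$ satisfies
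\[
\Lambda\lesssim\ell^2,\qquad R^Ne^\Lambda\leq N\big(RP(X)-\lambda'|O|\big)+1/n.
\]
\end{corollary}

\begin{proof}
Here $|\nabla v(\Zc)|=R^N/N$ and $\Zc_s\subset O+B_{n^{-10}}$. Use (\ref{crude2}), and Lemma \ref{chord} with a collar function of $X$, noting that $\int g\tr B\geq\int g\,b_N+\lambda'|O|$.
\end{proof}

\section{Almost isoperimetric sets}\label{iso}

We need a stability estimate whose constants do not depend on $n$. We follow the scheme used for the Sobolev inequality in \cite{DEFFL}: a truncation, a spectral gap, and a continuity argument. The spectral step goes back to Fuglede \cite{Fu}. For the averaging along rays, compare \cite{HL}.

\begin{proposition}\label{stable}
There is an absolute constant $\delta_0>0$ with the following property. Let $F$ be bounded, with $|F|=|B_1|$ and $P(F)=1+\delta/n$, where $\delta\leq\delta_0$. Then, after a translation,
\[
n\int_{F\triangle B_1}\min\big(1,n\big||x|-1\big|\big)\lesssim\delta,\qquad n\big|F\setminus B_{1+1/(200n)}\big|\lesssim\frac\delta{\log(1/\delta)}.
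\]
\end{proposition}

\begin{proof}
Write $x=r\omega$ and $y=r^{n/2}$, and let $\epsilon=10^{-3}$. We call $\{\epsilon<y<1+\epsilon\}$ the band. Let $\phi(r)$ satisfy $\phi(1)=0$, with $\phi'=r^{-n}\,dy/dr$ in the band and $\phi'=0$ elsewhere. Put
\[
\mathcal A(F)=N\min_{x_0}\Big(\int_F\phi(|x-x_0|)-\int_{B_1}\phi(|x|)\Big),
\]
and translate so that $x_0=0$. Then $\mathcal A(F)$ is comparable to the first quantity in the statement.

It suffices to treat the case $\mathcal A(F)\leq a_0$, with $a_0$ a small absolute constant. Indeed, finitely many polarizations bring $F$ arbitrarily close to a ball in $L^1$, and polarization does not increase the perimeter \cite{BS}. Each polarization is reached continuously in $L^1$ by sliding its hyperplane in from infinity. So if $\mathcal A(F)>a_0$, some set of the same volume and no larger perimeter has $\mathcal A=a_0$. This forces $\delta\geq ca_0$.

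{\em Removing the outer part.} Let $t=\omega\cdot\nu$ and $T(F)=\int_{\partial F}(1-t)$. Define $m(y)=2Ny(y^{2/n}-1)$, so that $N\,d(r^N-r^n)=m\,dy+d(r^N)$ and $\int_0^1m=-1$. By the divergence theorem, any bounded set $F'$ with $f=N|F'|$ satisfies
\begin{equation}\label{radial}
N(P(F')-f)=NT(F')-\iint\chi_{F'}\,m\,dy\,d\omega-f.
\end{equation}

Let $\tilde F$ be the image of $F\cap\{y>1+\epsilon\}$ under $y\mapsto\tilde y=y-1-\epsilon$, and let $\tilde f=N|\tilde F|$. With $\vartheta=(\tilde y/y)^2$, this map multiplies the radial part of the vector area element by $\vartheta$ and its angular part by $\sqrt\vartheta$. So the integrand $1-t$ becomes $\sqrt{\vartheta^2t^2+\vartheta(1-t^2)}-\vartheta t$, which is at most $1-t-(1-\vartheta)t_-$.

Let $T_{\rm in}$ and $T_{\rm b}$ be the contributions to $T(F)$ of $\{y\leq\epsilon\}$ and of the band. Apply (\ref{radial}) to $F$ and $\tilde F$, and (\ref{isop}) to $\tilde F$. We obtain
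\begin{equation}\label{split}
\frac Nn\delta\geq N\Big(T_{\rm in}+T_{\rm b}+\frac12\int_{\partial F\cap\{1+\epsilon\leq y<2\}}t_-\Big)+\tilde f\log\frac1{\tilde f}-\int\beta(\omega)\,d\omega,
\end{equation}
where $\beta=\int(\chi_F-\chi_{B_1})\big(m(y)-m(\tilde y)\chi_{\{\tilde y>0\}}\big)\,dy$.

{\em Estimating along rays.} Put $u(\omega)=\epsilon-1+\int_\epsilon^{1+\epsilon}\chi_F\,dy$ and $T_-=\int_{\partial F\cap\{y<2\}}t_-$. For $y\geq2$ we have $m(y)-m(\tilde y)\lesssim\tilde y^{1+2/n}$, so this range contributes at most $C\tilde f$ to $\int\beta$. For $y<2$ the integrand is bounded. So the rays which enter $F$ somewhere in $\{\epsilon<y<2\}$ contribute at most $CT_-$.

Every other ray meets $F\cap\{\epsilon<y<2\}$ in an interval $(\epsilon,y_0)$. If it is empty, the range $y<2$ contributes at most $1\leq2u^2$. Suppose it is not empty. Since $|m|\leq4.2|y-1|$ for $y\leq1+\epsilon$, the band contributes at most $2.1u^2$. If $y_0>1+\epsilon$, then $u=\epsilon$ and the range $(1+\epsilon,y_0)$ adds at most $C\tilde y_0\leq\epsilon^3+C\tilde y_0^2$. Finally, if the ray last enters $F$ at radius $r_*$ below the band, the range $y\leq\epsilon$ adds at most $Nr_*^n$. These last terms integrate to at most $NT_{\rm in}/2$. Altogether
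\begin{equation}\label{rays}
\int\beta\leq\frac52\int u^2+\frac N2T_{\rm in}+C(\tilde f+T_-).
\end{equation}
The same description of the rays and the condition $|F|=|B_1|$ give
\begin{equation}\label{mean}
\mathcal A(F)+\Big|\int u\Big|\lesssim\int u^2+\tilde f+T_-.
\end{equation}

{\em The spectral gap.} By the choice of $x_0$, the function $u_0=u-\int u$ is orthogonal to the spherical harmonics of degrees $0$ and $1$. Solve $-\Delta\psi=u_0$ on $\mathbb S^n$. Then $\int|\nabla\psi|^2\leq\frac1{2N}\int u_0^2$. The gradient bound for the heat semigroup on the sphere \cite{BGL} gives $|\nabla\psi|\lesssim n^{-1/2}$. Put $s=4|\nabla\psi|/y$. The divergence theorem for the angular field $y^{-1}\nabla\psi$ yields
\[
\frac8n\int u_0^2\leq\int_{\partial F\cap{\rm band}}s\sqrt{1-t^2}\leq T_{\rm b}+\int_{\partial F\cap{\rm band}}|t|\big(1-\sqrt{1-s^2}\big).
\]
The last integral is at most $(8+o(1))\int|\nabla\psi|^2+CT_-/n$. Hence
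\[
(4-o(1))\int u_0^2\leq nT_{\rm b}+CT_-.
\]

If $a_0$ is small, so are $\tilde f$ and $\int u$. Combining the last inequality with (\ref{split})--(\ref{mean}), we find
\[
\int u^2+nT_-+\tilde f\log(1/\tilde f)\lesssim\delta.
\]
Since $n|F\cap\{y>1+2\epsilon\}|\lesssim\tilde f$, both assertions follow.
\end{proof}

\section{The flux inequality and the outer sheet}\label{flux}

Fix a smooth function $\mathfrak m(s)\geq s$ with $0\leq\mathfrak m'\leq1$, which equals $s$ for $s\geq1-1/n$ and is constant for $s\leq1-2/n$. For a vector field $\Xi$ with $|\Xi|\leq1$ we now write
\[
t=\Xi\cdot\nu,\qquad T(F)=\int_{\partial F}(1-t)=P(F)-\int_F\dv\Xi.
\]
Note that $|\nu-\Xi|^2\leq2(1-t)$.

\begin{definition}\label{adm}
A smooth gradient field $Y$, with $B=\nabla Y$, is {\em admissible}, with level $\lambda\in[n-C\ell^2,n+1]$ and defect $\Dc\geq\gamma$, if there are a compact set $O$, a field $\Xi$ and a Lipschitz function $0\leq\zeta\leq1$ with the following properties.
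\begin{enumerate}
\item[(A1)] $\Hc(\Sigma\setminus O)+\Hc(\partial F\setminus O)+|F_2\setminus O|\leq n^{-8}\Dc$ for every hull $F$.
\item[(A2)] Everywhere $|Y|\leq1+1/n$, $-1\leq B\leq K$, $\Sc(B)\geq-1$ and $\tr B\leq n+CK^4$. On $O$ we have $\Sc(B)\geq\lambda$ and $|B-I|^2\lesssim K^2+nK^{-3}(\Sc(B)-\lambda)$.
\item[(A3)] Either (I) $|Y|\leq1$, $\Xi=Y$ and $\zeta\equiv1$, or (II) $P(F_2)\leq2$, $\Xi=Y/\mathfrak m(|Y|)$ and $Y=x$ on $\{\zeta<1\}$.
\item[(A4)] $\displaystyle\int_{\partial F_2}\zeta+\int_{F_2}(n\zeta+|\nabla\zeta|)+nT(F_2)+n\int_{F_2\cap O\cap\{\zeta=1\}}(\Sc(B)-\lambda)\lesssim K^2\Dc$.
\end{enumerate}
\end{definition}

In both cases $\Xi$ is $3K$-Lipschitz and $-CK\leq\dv\Xi\leq n+CK^4$. On $O$ we have $\dv\Xi\geq\Sc(B)-C$ and $\dv^T\Xi\geq n-CK$. By (\ref{gam}),
\begin{equation}\label{T1}
T(F_1)\lesssim K^3\Dc/n.
\end{equation}
The integrands in the error terms below are $O(n^2)$. By (A1), the complement of $O$ then contributes $O(n^{-6}\Dc)$, which we do not mention again.

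The Newton tensor $(\tr B)I-B$ is divergence free; compare \cite{R} and \cite{dLG}. Applying it to $Y$, we get for every hull
\begin{equation}\label{newton}
\int_{\partial F}\dv^TY=\int_F\big((\tr B)^2-|B|^2\big)+\int_{\partial F}\big((1-Y\cdot\nu)\tr B-B(\nu-Y,\nu)\big).
\end{equation}
We write $S=B-I$, which vanishes on $\{\zeta<1\}$.

\begin{proposition}\label{reilly}
If there is an admissible field, then
\[
M(F_2)-nP(F_2)\geq n\big(P(F_2)-N|F_2|\big)-C\Dc/K.
\]
\end{proposition}

\begin{proof}
Write $1-Y\cdot\nu=a+\beta$, where $a=|\nu-Y|^2/2$ and $\beta=(1-|Y|^2)/2$. Apply the first variation formula to $(1+\beta)Y$. Then use (\ref{newton}) and $P(F_2)=\int_{\partial F_2}(a+\beta)+\int_{F_2}\tr B$. The result is
\begin{align*}
&M(F_2)-nP(F_2)-n\big(P(F_2)-N|F_2|\big)\\
&\quad=\int_{\partial F_2}\Big(H\big((1+\beta)a+\beta^2\big)-(n+2)a+(a+\beta)^2\Big)+\int_{F_2}\big((\tr S)^2-|S|^2\big)\\
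&\qquad+\int_{\partial F_2}\Big(\beta\big(\tr S-S(\nu,\nu)\big)+(a+\beta)\big(\tr S-S(Y,\nu)\big)-S(\nu-Y,\nu-Y)\Big).
\end{align*}
We have $H\geq h_2$ and $\beta\geq-2/n$. Also $a\lesssim1-t+\beta^2$, since $|Y-\Xi|\lesssim|\beta|$. So on $O$ the sum of the two boundary integrands is at least
\[
n\beta^2/2-CK^4(1-t)-CK^4|\beta|\zeta\geq-CK^4(1-t)-CK^8\zeta/n.
\]
By (A2) and (A4), $\int_{F_2}|S|^2\lesssim\Dc/K$. The assertion now follows from (A4).
\end{proof}

The next result is the comparison between $\Sigma$ and its least area enclosure. Put
\[
e=\dv^TY-\lambda.
\]
Then $e\geq0$ on $O$, and $e\lesssim K^4$ everywhere.

\begin{proposition}\label{sheet}
Let $Y$ be admissible, with $\Dc\geq\exp(-K^{20})$. Suppose that
\begin{gather}
G:=\int_\Sigma(|H|-Ht)\lesssim K^6\Dc+T(F_0)+n|F_1\setminus F_0|,\label{H1}\\
M(\Omega)-\int_{\partial F}\dv^T\Xi\lesssim n\big(\Dc+T(F)+|F_1\setminus F|\big)\quad\text{for every hull }F\subset F_1.\label{H2}
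\end{gather}
Then $\int_\Sigma e\geq\int_{\partial F_0}e-\Dc/K$.
\end{proposition}

\begin{proof}
{\em Step 1: the sheet.} Let $\Phi_s$ be the flow of $\Xi$, let $d=n^{-5/4}$, and call $F_1\cap\Phi_{-d}(F_1)$ the core. For $|s|\leq3d$ the Jacobian of $\Phi_s$ is $1+o(1)$. Choose a smooth $p$ with $|p|\leq k$, such that $p=-k$ off the core and $p=k$ on the core, except for a set of volume at most $n^{-10}\Dc$.

Let $E\supset\Omega$ minimize $P(E)-\int_Ep$. Since $F_1$ is outward minimizing, $E\subset F_1$, so $E$ is a hull. Put $T=T(E)+T(F_1)$ and $W=|F_1\setminus E|$. Let $W_1$ be the part of this volume outside the core. Minimality of $F_1$ and of $E$ gives
\[
-h_1W\leq P(E)-P(F_1)\leq kW_1-k(W-W_1)+n^{-8}\Dc.
\]
Each point of $F_1$ outside the core flows to $\partial F_1$ within time $d$. Hence
\begin{equation}\label{TW}
\begin{gathered}
T\lesssim T(F_1)+kW+n^{-8}\Dc,\qquad W\lesssim\int_0^d\alpha(s)\,ds+n^{-8}\Dc,\\
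\alpha(s)=\Hc\big(\partial F_1\setminus\Phi_s(E)\big).
\end{gathered}
\end{equation}

Let $r=C\log K$ be such that $e^{-c_0r}\leq K^{-50}$. Fix $s\leq d$ and put $\sigma=s/(10r)$. Let $\mu=(1-t)\Hc|_{\partial E}$, and define $D$ using $g=\max(\chi_E,\min(1,\sigma Q_\sigma\mu))$.

{\em Step 2: crossing estimates.} We claim that
\begin{gather}
|E\cap\{D\geq2\}|\lesssim\sigma T,\qquad\Hc(\partial E\cap\{D\geq3\})\lesssim T,\label{cross1}\\
|\{D\leq r+2\}\setminus\Phi_{s'}(E)|\lesssim e^{r^2}sT\quad\text{for }s\leq s'\leq3s.\label{cross2}
\end{gather}
We discard the event $|z|^2>2N$, which has probability at most $e^{-cn}$. Then $\Xi$ and $z\cdot\Xi$ vary by $o(1)$ along the paths used below.

Consider the event that $z\cdot\Xi(x)\leq-1$ or $|\Xi(x)|\leq0.9$. It has probability at least $1/8$. If $x\in E$ and $D(x)\geq2$, then with probability at least $1/20$ this event occurs and the segment $[x,x+\sigma z]$ leaves $E$. At an exit point, either $1-t\geq1/20$ or $z\cdot\nu\leq z\cdot(\nu-\Xi)-1/2$. So the expected outward flux of these segments is at most $C\sigma(1-t)$ per unit area of $\partial E$. This proves the first inequality. The second follows from it by the divergence theorem, applied to $\Xi$ times a cutoff of $D$.

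If $D(x)\leq r+2$, then either $\sigma Q_{\sqrt2\sigma}\mu(x)\geq e^{-r^2}$ or $Q_\sigma\chi_E(x)\geq e^{-r^2}$. The first set has volume at most $e^{r^2}\sigma T$. On the second, with probability at least $e^{-r^2}/2$ we have both $x+\sigma z\in E$ and $z\cdot\Xi(x)\geq-3r$. If also $\Phi_{-s'}(x)\notin E$, then the path $\Phi_{-us'}(x)+(1-u)\sigma z$, $0\leq u\leq1$, leaves $E$. Its normal velocity at an exit point is at most
\[
s'(1-t)+\sigma|z\cdot(\nu-\Xi)|-s'/2.
\]
The expectation of the positive part is at most $Cs(1-t)$, and (\ref{cross2}) follows.

{\em Step 3: little curvature lies far from the sheet.} Let $\varphi=\psi_r(D)$, $m=\int_{\partial E}\varphi$ and $\epsilon=K^{-50}T$. By (\ref{weight}) and (\ref{cross1}),
\[
\sigma\int_{\partial E}|\nabla\varphi|\leq c_0m+C\epsilon.
\]
In the same way (\ref{ch2}) gives $\int_E\varphi\lesssim\sigma(m+\epsilon)$, and so
\[
m-\int\varphi\,d\mu=\int_E\dv(\varphi\Xi)\leq(Cc_0+o(1))m+C\epsilon.
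\]
Since $|H|\leq k$ on $\partial E\setminus\Sigma$, the first variation formula for $\varphi\Xi$ gives
\[
\int_{\partial E}\varphi|H|\leq G+3km+\int_{\partial E}|\nabla\varphi|.
\]
Insert these three estimates in (\ref{ch1}). As $c_0$ and $k\sigma$ are small, we get $m\lesssim\sigma G+\epsilon$. Therefore
\begin{equation}\label{force}
\int_{\partial E\cap\{D\geq r\}}|H|\lesssim G+K^{-50}T/\sigma.
\end{equation}

{\em Step 4: little of $\partial F_1$ lies far from the sheet.} Let $f$ be a cutoff of $D$, equal to $0$ for $D\leq r$ and to $1$ for $D\geq r+1$. We claim that
\begin{equation}\label{grad}
\sigma^2\int_{\partial F_1}|\nabla^Tf|^2\leq n^{o(1)}(T+\Dc).
\end{equation}
In case (I) this is immediate from (A4).

In case (II), by (\ref{local}) and (A4), we need only consider points with $\zeta<1$ and $t\geq1/2$. There $1/3\leq|x|\leq1+1/n$ and
\[
\sigma|\nabla^Tf|\lesssim e^{r^2}\sigma|x\wedge\nabla Q_\sigma g|+\sqrt{1-t}.
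\]
Write $g=\chi_{E\cap B_2}+g_1$. By the Cauchy-Schwarz inequality and (A4),
\[
\sigma^2|\nabla Q_\sigma g_1|^2\leq Q_\sigma g_1\leq\sigma Q_{\sqrt2\sigma}\mu+\Dc.
\]
For the other summand we use that rotations commute with $Q_\sigma$, and that $|y\wedge\nu|^2\lesssim1-t+\zeta$ at $y\in\partial E\cap B_2$. The divergence theorem gives $\sigma Q_\sigma(\Hc|_{\partial E})\lesssim1+\sigma Q_\sigma\mu$. So another use of the Cauchy-Schwarz inequality yields
\[
\sigma^2|x\wedge\nabla Q_\sigma g|^2\lesssim\min\big(1,\sigma Q_\sigma(\mu+Q_\sigma\mu+\zeta\Hc|_{\partial E})\big)+\Dc.
\]
For a measure $\mu'$ of mass $m'$ we have $\sigma\int|\Xi\cdot\nabla Q_\sigma\mu'|\lesssim m'$. So the divergence theorem in $F_1$ gives $\int_{\partial F_1}\min(1,\sigma Q_\sigma\mu')\lesssim T+m'$. Since $e^{Cr^2}=n^{o(1)}$ and $\int_{\partial E}\zeta\lesssim K^{22}\Dc$, this proves (\ref{grad}).

Now apply the first variation formula on $\partial F_1$ to $f\Xi$. On $O$ we have $\dv^T\Xi\geq n-CK$, whereas $H=h_1$ off $\Sigma$. Also $\Sigma\cap\partial F_1\subset\partial E$. By (\ref{T1}), (\ref{force}) and (\ref{grad}),
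\begin{equation}\label{far}
n\int_{\partial F_1}f\lesssim G+\Dc+\sigma^{-1}\big(K^{-50}T+n^{-1/2+o(1)}(T+\Dc)\big).
\end{equation}

{\em Step 5: summing over scales.} Between two exits from $F_1$, a flow line must enter $F_1$. So any $S'\subset\partial F_1$ satisfies
\[
\Hc(S')\lesssim\sigma^{-1}\Big|\bigcup_{0\leq u\leq\sigma}\Phi_u(S')\Big|+T.
\]
Apply this, within $\{D\leq r+1\}$, to the superlevel sets of $x\mapsto\int_s^{2s}(1-\chi_E(\Phi_{-s'}x))\,ds'$. With (\ref{cross2}) we get
\[
\int_s^{2s}\alpha\lesssim s\int_{\partial F_1}f+n^{o(1)}sT.
\]
Sum over dyadic $s$ between $\exp(-K^{21})$ and $d$. There are at most $CK^{21}$ terms, and the smaller values of $s$ contribute negligibly to (\ref{TW}). By (\ref{far}),
\[
nW\leq K^{-25}T+n^{-1/2+o(1)}\Dc+n^{-5/4+o(1)}G.
\]
As $k=nK^{20}$, we can absorb $T$ by (\ref{TW}). This gives
\begin{equation}\label{small}
T+nW\leq n^{-1/2+o(1)}\Dc+n^{-5/4+o(1)}G.
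\end{equation}

{\em Step 6: almost all of the sheet belongs to $\Sigma$.} Follow for time $d$ a flow line which leaves $E$ at a point of the core. Either it stays in $F_1\setminus E$, or it enters $E$ again, or it leaves and then enters $F_1$. Hence the area of $\partial E$ in the core is at most $C(T+W/d)$.

Let $A_E=\Hc(\partial E\setminus\Sigma)$. We have $\int_{\partial E}\dv^T\Xi\leq M(\Omega)+\int_{\partial E\setminus\Sigma}pt$, and $p=-k$ off the core. So (\ref{H2}) gives
\[
A_E\lesssim K^{-20}\Dc+T+W/d.
\]
From $P(F_0)\leq P(F_0\cup E)$ we get $P(E\setminus F_0)\lesssim A_E$. By (\ref{isop}), $n|E\setminus F_0|\lesssim A_E$. Since $P(E)\geq P(F_0)$, the definition of $T(\cdot)$ now gives
\[
T(F_0)+\big(P(E)-P(F_0)\big)+n|F_1\setminus F_0|\lesssim T+nW+A_E.
\]
Together with (\ref{H1}) and (\ref{small}), these estimates show that $G\lesssim K^6\Dc$. Therefore $T\leq n^{-1/3}\Dc$ and
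\begin{equation}\label{final}
A_E+T(F_0)+\big(P(E)-P(F_0)\big)+n|E\triangle F_0|\lesssim K^{-20}\Dc.
\end{equation}

{\em Step 7: comparing fluxes.} We can rewrite (\ref{newton}) as
\[
\int_{\partial F}(\dv^TY-n)=\int_F\big(n\tr S+(\tr S)^2-|S|^2\big)+\int_{\partial F}\big((1-Y\cdot\nu)\tr S-S(\nu-Y,\nu)\big).
\]
On $O$ the first integrand on the right is $O(nK^4)$, and the second is $O(K^4\zeta(\sqrt{1-t}+1/n))$. By (\ref{local}), $\int_{\partial F_0}\zeta\lesssim K^2\Dc$ and $\int_{\partial E}\zeta\lesssim K^{22}\Dc$. Take $F=E$ and $F=F_0$, and use (\ref{final}) and the Cauchy-Schwarz inequality. We find that $\int_{\partial E}e$ and $\int_{\partial F_0}e$ differ by $O(K^{-5}\Dc)$. Finally, $e\geq0$ on $O$, so $\int_\Sigma e\geq\int_{\partial E}e-CK^4A_E-n^{-6}\Dc$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

We assume that $M(\Omega)\leq nA^{(n-1)/n}$ and show that $\Omega$ is a ball. Let
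\[
A_0=A-P(F_0)\geq0,\qquad M_0=M(\Omega)-M(F_0)=\int_{\Sigma\setminus\partial F_0}|H|.
\]
Subtracting the first variation formulae for $\Sigma$ and $\partial F_0$, we get
\begin{equation}\label{diff}
\int_{\Sigma\setminus\partial F_0}HY\cdot\nu=\lambda A_0+\int_\Sigma e-\int_{\partial F_0}e.
\end{equation}

\subsection{The hull is nearly round}

Recall that $A=1$. Put
\[
f=N|F_2|,\qquad\delta_1=N(P(F_2)-f),\qquad\Dc=\ell^2(1+P(F_2))+|\delta_1|+\gamma.
\]
By (\ref{isop}), $\delta_1\geq-f\log f$ and $f\leq2P(F_2)$. Also $f\leq N$ and $\Dc\leq n^3$.

Take $O$ from Proposition \ref{thick}, with $R_1=-1$ and $a=Cn\Dc$. Apply Proposition \ref{exist} with $R=1$ and $\lambda=n+1$, and put $\Lambda=n-\lambda'$. By Corollary \ref{ergodic}, either $\Lambda=-1$ or
\begin{equation}\label{Lam}
-1<\Lambda\lesssim\ell^2,\qquad e^\Lambda\leq\delta_1+(1+\Lambda)f+o(1).
\end{equation}

Let $Y$ be a very fine mollification of $\nabla v$. It is admissible of type (I), with level $\lambda=\lambda'-1/n$. Indeed, the conditions in (A2) are convex in $B$ and follow from Proposition \ref{exist}(a). Condition (A4) follows from
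\[
T(F_2)+\int_{F_2}(\Sc(B)-\lambda)\leq P(F_2)-\lambda|F_2|\lesssim\Dc/n.
\]
Hypotheses (\ref{H1}) and (\ref{H2}) hold because $M(\Omega)\leq n$ and $\dv^TY\geq\lambda$ on $O$.

Propositions \ref{mono}, \ref{reilly} and \ref{sheet}, together with (\ref{diff}), now give
\[
0\geq M(\Omega)-n=M(F_0)-nP(F_0)+M_0-nA_0\geq\delta_1+\gamma-\Lambda A_0-C\Dc/K.
\]
Since $P(F_2)\leq1+C\gamma/K$ and $\delta_1\geq-C\ell P(F_2)$, this implies $\Dc\lesssim\ell^2$. Hence
\begin{equation}\label{rough}
\delta_1+\gamma\leq\Lambda A_0+O(\ell^{-3}),\qquad f=1-A_0+O(\ell^{-3}),\qquad\delta_1\geq-o(1).
\end{equation}
If (\ref{Lam}) holds, then $e^\Lambda\leq1+\Lambda-A_0+o(1)$, so $\Lambda$ and $A_0$ are $o(1)$. If $\Lambda=-1$, then (\ref{rough}) gives $A_0=o(1)$ directly. In both cases $A_0$, $\gamma$, $\delta_1$ and $f-1$ are $o(1)$.

\subsection{A field which is almost everywhere a dilation}

Rescale by a factor $1+o(1/n)$ so that $|F_2|=|B_1|$. This changes $A$, $h_1$ and $h_2$ by $o(1)$, which affects none of the results of Sections \ref{hulls} and \ref{flux}. From now on
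\[
P(F_2)=1+\delta/n,\qquad\Dc=\delta+\gamma+A_0=o(1),\qquad L_*=\min\big(n,\log(1/\delta)\big).
\]
By concavity, our assumption implies
\begin{equation}\label{assume}
M(\Omega)\leq(n-1)A+1.
\end{equation}
If $\Dc=0$, then $F_2$ is a ball which has least perimeter among sets containing $\Omega$. Its boundary is therefore contained in $\Sigma$. As the two have the same area, $\Omega$ is a ball. So we suppose that $\Dc>0$ and derive a contradiction.

Translate as in Proposition \ref{stable}. By the coarea formula we can choose generic radii $R_0<R_1<R$ between $1+\frac1{200n}$ and $1+\frac1{10n}$, at mutual distance at least $\frac1{100n}$, whose spheres meet $F_2$ in area $O(\delta/L_*)$. For such a radius $\rho$, inequality (\ref{isop}) for $F_2\cap B_\rho$ gives
\begin{equation}\label{outside}
\Hc(\partial F_2\setminus B_\rho)-\Hc(F_2\cap\partial B_\rho)\leq\delta/n+N|F_2\setminus B_\rho|.
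\end{equation}
Thus $P(F_2\setminus B_\rho)\lesssim\delta/L_*$.

Comparing $F_0$ with $\Omega\cup(F_2\setminus B_{R_0})$ shows that $\Hc(\Sigma\setminus B_{R_0})\lesssim\Dc$. So we may also assume that $\Sigma$ meets $\partial B_{R_1}$ transversally, in a set of $(n-1)$-dimensional measure $O(n\Dc)$. Every set containing $\Omega\cap B_{R_1}$ has perimeter at least $A-C\Dc$. Apply (\ref{afm}) to $\Omega\cap B_{R_1}$, with its edge rounded off. This gives $\int_{\Sigma\cap B_{R_1}}|H|\geq nA^{(n-1)/n}-Cn\Dc$, and hence $\int_{\Sigma\setminus B_{R_1}}|H|\lesssim n\Dc$. Therefore Proposition \ref{thick} applies with $a=Cn\Dc$, and
\[
O=\overline B_R\cup(\overline{F_2}\cap X)
\]
satisfies (A1).

Apply Proposition \ref{exist} with this $O$ and $R$, and with $\lambda=n-1/10$. In case (ii), Corollary \ref{ergodic} for $\overline{F_2\cup B_R}$ and (\ref{outside}) would give $e^\Lambda\leq(1+\Lambda)(1+o(1))$ with $\Lambda\geq1/10$, which is impossible. So we are in case (i). The function $w=q-v$ is nonnegative and $D^2w\leq I$. It follows that
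\begin{equation}\label{glaeser}
|\nabla w|^2\leq2w.
\end{equation}
Note that $\nabla v(x)=x$ on $\Cc$, so $\Cc\subset\overline B_R$.

\begin{lemma}\label{contact}
The set $U=B_R\setminus\Cc$ satisfies $n|U|\lesssim K^2\Dc/\sqrt{L_*}$.
\end{lemma}

\begin{proof}
Almost all of $U$ lies in $\nabla v(\Zc)$. We choose $\bar x\in\overline B_R$ whenever the fibre meets $\overline B_R$, and split $\Zc$ into four parts. Errors which vanish with the collar widths are omitted.

{\em Points with $\Gamma\geq K/8$.} The part of $\Zc_s$ near $X$ has volume at most $e^{C\ell^2}\Dc$. Consider the remaining points $y=(1-s)\bar x+sx'$ of $\Zc_s$, for which $\bar x$ is within $3n\eta$ of $B_R$. Along a fibre $w$ has second derivative $1-K$, so $w(y)\geq s|x'-\bar x|^2$. If $y\in B_R$, then $y\in U$. If $|y|>R+6n\eta$, then $|y|-R\leq2s|x'-\bar x|$, and by (\ref{glaeser}) the radial reflection of $y$ in $\partial B_R$ lies in $U$. So $|\Zc_s|\leq3|U|+e^{C\ell^2}\Dc$. By (\ref{crude2}), the image of this part has volume at most $n^{-5}(|U|+\Dc)$.

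{\em Points of $\Zc'$ with $\bar x$ within $3n\eta$ of $B_R$.} Use Lemma \ref{chord} with a collar function of $\overline B_R$. Since $B=I$ almost everywhere on $\Cc$,
\[
\int g\tr B\geq N|B_R\setminus U|+(n-\tfrac1{10})|U|+\int_{\R^N\setminus\Cc}g\,b_N.
\]
So the image has volume at most $\frac{11}{10}e^{-1/10}|U|$. This factor is less than $1$.

For the remaining points of $\Zc'$ the fibre misses $\overline B_R$. We write $\xi=\nabla v(x)$.

{\em Remaining points with $|\xi|\leq R-K^2/n$.} The function $v^*-q$ is nonnegative, and it vanishes on $\Cc$. By convexity of $v^*$, it is positive on the open ball with center $x$ and radius $|x-\xi|$. Let $b=K^2/(4n)$ and
\[
\xi'=\xi+b\,\frac{x-\xi}{|x-\xi|}.
\]
Then $(1+b/2)\xi'$ lies both in that ball and in $B_R$, hence in $U$.

The map $\xi\mapsto\xi'$ is injective, because $\xi\mapsto x$ is monotone and $|x-\xi|>b$. With $u=b/|x-\xi|$, its Jacobian is the determinant of $(1-u)I+uB^{-1}$ restricted to $(x-\xi)^\perp$. This is at least $(b_2\cdots b_N)^{-u}\geq e^{-2K}$, since $\det B\leq K$ and $b_1\geq e^{-K}$. As $(1+b/2)^N\geq e^{K^2/10}$, the image of this part has volume at most $e^{-K}|U|$.

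{\em Remaining points with $|\xi|>R-K^2/n$.} Use Lemma \ref{chord} with a collar function $g$ of $\overline{F_2}$ and with $S$ equal to this shell. Put $I=R|\nabla g|+\nabla v\cdot\nabla g$ and $\nu=-\nabla g/|\nabla g|$. A line meets $S$ in length at most $CK/\sqrt n$, and $|\xi|^2$ has total variation at most $CK^2/n$ there. On a half-line from $\nabla v$ along which $\xi\cdot\nu$ increases, points of $S$ satisfy $|\nu-\xi|^2\leq2(R-\nabla v\cdot\nu)+n^{-2}$. Writing $\nu\cdot d\xi=\xi\cdot d\xi+(\nu-\xi)\cdot d\xi$, we find
\[
I_S\lesssim\frac{K^2}n|\nabla g|+\frac K{\sqrt n}\sqrt{|\nabla g|\,I}.
\]
Outside $B_R$ the integral of $|\nabla g|$ is $O(\delta/L_*)$. Next,
\[
\int_{\partial B_R}(R-\partial_rv)=R^N-\int_{B_R}\tr B\leq2|U|.
\]
So the divergence theorem outside $B_R$ and (\ref{outside}) give $\int_{|x|>R}I\lesssim\Dc/n+|U|$. The image of this part thus has volume at most
\[
\frac{CK^2\delta}{nL_*}+CK\Big(\frac\delta{nL_*}\Big)^{1/2}\Big(\frac\Dc n+|U|\Big)^{1/2}.
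\]
Add the four estimates and absorb the terms containing $|U|$.
\end{proof}

Choose a smooth function $\Upsilon$ with $0\leq\Upsilon'\leq1$ and $0\leq s\Upsilon''(s)\leq1/20$, such that $\Upsilon=0$ on $[0,(c/n)^2]$ and $\Upsilon'=1$ on $[(20n)^{-2},\infty)$. This is possible for a small absolute constant $c$. Let $Y$ be a very fine mollification of $\nabla(q-\Upsilon(w))$, and let
\[
\zeta=\min(1,2n\sqrt w/c),\qquad\Xi=Y/\mathfrak m(|Y|),\qquad\lambda=n-\tfrac14,\qquad R'=1+\tfrac1{5n}.
\]
By (\ref{glaeser}), $|Y|\leq R'$. The Hessian of $q-\Upsilon(w)$ is a convex combination of $I$ and $D^2v$, minus a matrix of rank one and trace at most $1/10$. So (A2) and (A3)(II) hold.

By Lemma \ref{contact} and Proposition \ref{stable}, $\int_{F_2}(n\zeta+|\nabla\zeta|)\lesssim K^2\Dc/\sqrt{L_*}$. Let $j=\dv(x/\mathfrak m(|x|))$ for $|x|\leq1+1/n$, and $j=n$ elsewhere. Then $\int_{B_1}j=1$ and $|j-n|\lesssim\min(1,n||x|-1|)$. So $\int_{F_2}j\geq1-C\delta/n$. We have $\dv\Xi=j$ where $\zeta<1$, and $\dv\Xi\geq j+\Sc(B)-\lambda-C$ on $O$. This bounds the last two terms of (A4). The divergence theorem for $\zeta\Xi$ then gives
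\begin{equation}\label{zeta}
\int_{\partial F_2}\zeta+\int_{F_2}(n\zeta+|\nabla\zeta|)\lesssim K^2\Dc/\sqrt{L_*}.
\end{equation}
Thus $Y$ is admissible.

\subsection{The conclusion}

We claim that
\begin{equation}\label{claim}
\int_\Sigma e\geq\int_{\partial F_0}e-\Dc/K.
\end{equation}
Compare $F_0$ with $\Omega\cup(F_2\cap\{\zeta>s\})$ and integrate in $s$. By (\ref{zeta}), this gives $\int_\Sigma(1-\zeta)\geq P(F_0)-CK^2\Dc/\sqrt{L_*}$. Since $e=1/4$ where $\zeta<1$, we deduce from (\ref{local}) that
\begin{equation}\label{easy}
\int_\Sigma e\geq\int_{\partial F_0}e-CK^6\Dc/\sqrt{L_*}.
\end{equation}
This proves (\ref{claim}) if $L_*\geq K^{20}$.

Otherwise $\Dc\geq\delta\geq\exp(-K^{20})$, and it remains to check the hypotheses of Proposition \ref{sheet}. With $\mathfrak m=\mathfrak m(|x|)$, let $X_0=(n/\mathfrak m-n+1)x/\mathfrak m$ for $|x|\leq1+1/n$, cut off radially so as to vanish for $|x|\geq1+2/n$. Then $\int_{B_1}\dv X_0=1$ and $|\dv X_0|\lesssim n\min(1,n||x|-1|)$. On $O$,
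\[
\dv^T\Xi\geq n-1+X_0\cdot\nu-C(1-t)-CK\zeta.
\]
By Proposition \ref{stable} and (\ref{gam}), every hull $F\subset F_1$ therefore satisfies
\begin{equation}\label{balance}
\int_{\partial F}\dv^T\Xi\geq(n-1)P(F)+1-C\Big(\Dc+T(F)+n|F_1\setminus F|+K\int_{\partial F}\zeta\Big).
\end{equation}
As $P(F)\geq A-A_0$, this and (\ref{assume}) give (\ref{H2}).

For (\ref{H1}), put $G_0=\int_{\Sigma\setminus\partial F_0}(|H|-HY\cdot\nu/R')$ and $G_1=\int_{\partial F_0}H(1-t)$. Both are nonnegative, and $G\lesssim G_0+G_1$. Since $\lambda/R'\geq n-1/2$, relations (\ref{diff}), (\ref{assume}) and (\ref{easy}) give
\[
G_0+M(F_0)-(n-1)P(F_0)-1\lesssim K^6\Dc.
\]
Together with (\ref{balance}) for $F=F_0$, this proves (\ref{H1}). So (\ref{claim}) holds in all cases.

Finally, (\ref{diff}) and (\ref{claim}) give $M_0\geq(n-\frac12)A_0-\Dc/K$. Propositions \ref{mono} and \ref{reilly} give $M(F_0)-(n-1)P(F_0)\geq1+\delta+\gamma-C\Dc/K$. Adding,
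\[
M(\Omega)-(n-1)A-1\geq\delta+\gamma+\tfrac12A_0-C\Dc/K\geq\Dc/4>0.
\]
This contradicts (\ref{assume}) and completes the proof of Theorem \ref{main}.

\end{document}
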